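\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[The butterfly velocity of disordered fermions]{On the butterfly velocity of weakly interacting disordered fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study lattice fermions at arbitrary density in a random potential, with a finite-range interaction of strength $U$. We prove that the Lieb--Robinson velocity is at most $U^\alpha$ for some $\alpha>0$ and all small $U$. The bound holds for all times, in every dimension, and at every fixed disorder strength, however weak. It therefore covers the metallic regime, where it confirms the prediction that the butterfly velocity vanishes with the interaction. In place of localization in the bulk of the spectrum, the proof uses the backscattering forced by time-reversal symmetry.
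\end{abstract}
\maketitle

\section{Introduction}

Local operators in a quantum lattice system spread with a finite speed \cite{LR}. When the spreading is measured by out-of-time-ordered correlators, this speed is called the butterfly velocity $v_B$. For a clean Fermi gas it is comparable to the band velocity. Swingle and Chowdhury \cite{SC} conjectured that a disordered metal behaves differently. Although the metal conducts, $v_B$ should vanish as the interaction is turned off, following the law $v_B\sim\sqrt{D\Gamma}$, where $D$ is the diffusion constant and $\Gamma$ the inelastic scattering rate. Diagrammatic and kinetic calculations support this picture \cite{PCSS,ABM}.

The usual Lieb--Robinson bound cannot detect the effect, since its velocity is set by the hopping and does not depend on the potential. Known improvements rely on localization or strong disorder. They concern the random XY chain \cite{HSS}, strongly disordered interacting chains \cite{DGHP,MBL}, non-resonant spin systems in any dimension \cite{MLL}, and mean-field bosons \cite{LRZ}. For weak disorder, Acu\~na Flores, Henheik, Lemm and Toniolo \cite{AHLT} transferred the one-body diffusion estimates of \cite{BDH} to interacting fermions. Their result holds up to a time limited by inverse powers of both the disorder and the interaction, so it does not constrain the asymptotic velocity. The following question remains.

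\medskip
\textit{Problem 1:} Show that the butterfly velocity of a disordered metal tends to zero with the interaction, at fixed disorder strength.
\medskip

We solve Problem 1, with a power-law rate and in operator norm.

\subsection{Summary of setup and main result}
The model case is the Anderson--Hubbard Hamiltonian
\begin{equation}\label{AH}
H=-\sum_{x\sim y,\,\sigma}a^*_{x\sigma}a_{y\sigma}+\sum_{x,\sigma}\om_xn_{x\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow}
\end{equation}
on $\Z^d$, where the $\om_x$ are independent and uniform on $[-W,W]$. Fix any $d\ge1$ and $W>0$. For small $U>0$ and local observables $A,B$ at distance $r$, we prove that almost surely
\[
\|[A(t),B]\|\lesssim e^{-\sqrt U\,(r-U^\alpha t)}\qquad\text{for all }t\ge0 .
\]
There is no restriction on the density, the temperature or the volume.

\subsection{Organization of the paper}
Section \ref{s:setup} contains the precise statements, and Section \ref{s:prelim} collects standard facts. In Section \ref{s:one} we prove the one-body estimate that we need, and in Section \ref{s:many} we prove the main theorem. A local lower bound on the scattering rate, used in Section \ref{s:one}, is proved in Section \ref{s:rate}.

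\section{Setup and main results}\label{s:setup}

On $\ell^2(\Z^d)$ let
\[
(h\psi)(x)=-\sum_{y\sim x}\psi(y)+\om_x\psi(x),\qquad u_t=e^{-ith},\qquad G(z)=(h-z)^{-1},
\]
where $y\sim x$ denotes nearest neighbors. On the fermionic Fock space over $\ell^2(\Z^d)\otimes\mathbb C^\nu$ we consider
\[
H(t)=\mathrm d\Gamma(h\otimes1)+V(t),\qquad V(t)=\sum_{x\in\Lambda}V_x(t),
\]
with $\Lambda\subset\Z^d$ finite. The Heisenberg evolution from time $0$ to time $t$ is denoted by $\tau_t$. Our bounds are uniform in $\Lambda$, so they pass to the limit $\Lambda\uparrow\Z^d$.

\medskip
\noindent\textbf{Notation.} We write $|x|$ for the maximum norm and $\Lambda_R(x)=\{y:|y-x|\le R\}$. An observable is supported in $X$ if it is a polynomial in the $a_{x\sigma},a^*_{x\sigma}$ with $x\in X$. For observables of definite parity, $[A,B]$ is the anticommutator if both are odd, and the commutator otherwise. Constants $C,c>0$ may depend on $d$, $\nu$ and the data in the assumptions below, but not on $U$.

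\subsection{Assumptions}
\begin{itemize}
\item[(A1)] The $\om_x$ are i.i.d.\ with a density $\rho$ supported on $J=[-W,W]$, where $W>0$, and $0<\rho_-\le\rho\le\rho_+$ on $J$.
\item[(A2)] Each $V_x(t)$ is even, self-adjoint, continuous in $t$, supported in $\Lambda_{R_*}(x)$ for a fixed $R_*$, and satisfies $\|V_x(t)\|\le U$.
\end{itemize}
The interaction may depend on $\om$. It need not conserve the particle number or respect time reversal.

\subsection{Main results}

\begin{theorem}[Small Lieb--Robinson velocity at every disorder]\label{main}
Assume \textup{(A1)}. There are $\alpha,U_0>0$ with the following property. For every $0<U\le U_0$ there are random variables $\Xi_x$, $x\in\Z^d$, with $\E\,\Xi_x\le U^{-1}$, such that almost surely
\begin{equation}\label{LRB}
\|[\tau_t(A),B]\|\le\|A\|\,\|B\|\sum_{x\in X}\Xi_x\,e^{-\sqrt U\,(\dist(x,Y)-U^\alpha t)} .
\end{equation}
This holds simultaneously for all $t\ge0$, all $\Lambda$, all interactions satisfying \textup{(A2)}, and all $A,B$ of definite parity supported in finite sets $X,Y$.
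\end{theorem}

Let $B_y$ be the translate of $B$ by $y$. The butterfly velocity $v_B$ of a state $\langle\cdot\rangle$ is the infimum of all $v>0$ such that, for all local $A,B$ of definite parity,
\[
\lim_{t\to\infty}\ \sup_{|y|\ge vt}\big\langle[\tau_t(A),B_y]^*[\tau_t(A),B_y]\big\rangle=0 .
\]

\begin{corollary}[Butterfly velocity]
For $0<U\le U_0$, almost surely $v_B\le U^\alpha$ in every state.
\end{corollary}
\begin{proof}
The expectation is at most $\|[\tau_t(A),B_y]\|^2$. If $v>U^\alpha$, then by \eqref{LRB} this decays exponentially in $t$, uniformly in $|y|\ge vt$.
\end{proof}

The one-body input to Theorem \ref{main} is the following tail bound. A bound on the mean square displacement would not suffice for our argument, because the interaction can amplify a small, fast component of the wave.

\begin{theorem}[Tails of the free evolution]\label{onebody}
Assume \textup{(A1)}. For every $k\ge1$ there are $\delta\in(0,\frac12]$ and $C_k<\infty$ such that
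\[
\E\sum_{|x|>t^{1-\delta}}|u_t(x,0)|^2\le C_kt^{-k},\qquad t\ge1 .
\]
\end{theorem}

\subsection{Examples}
Theorem \ref{main} applies to \eqref{AH} for every $W>0$. For $d\ge3$ and small $W$, the preprint \cite{OA} reports absolutely continuous spectrum for $h$. For $d=3$, \cite{Ga} proposes a proof of one-body diffusion in an energy window. Localization methods are thus not expected to apply in this regime. We use neither result.

The theorem also covers spinless fermions with a weak nearest-neighbor interaction, and any weak local driving or bounded continuous noise added to these models.

\subsection{Discussion}
The many-body step is carried out in the interaction picture relative to $h$. For a localized $h$, this picture was used for mean-field bosons by Lemm, Rademacher and Zhang \cite{LRZ}. We iterate anticommutators as in \cite{GNRS}. To reach all times, we measure distance in a random metric that collapses the regions where the free motion is atypically fast. This metric is controlled by a standard first-passage argument \cite{Ke}.

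Absence of ballistic motion is classical for pure point spectrum \cite{Si}, but it fails for random operators on trees \cite{AW}. The proof of Theorem \ref{onebody} follows a principle familiar from random walks: reversibility and slow volume growth force zero speed \cite{KV,Ca}. As in Aizenman and Burchard \cite{AB}, we obtain a power law by excluding straight runs on every scale. The specifically quantum step is Lemma \ref{slab}. It says that a family of waves moving at the maximal speed cannot cross a slab without being randomized by it.

Our exponent $\alpha$ is small and depends on $\rho$. We do not prove the finer law $v_B\sim\sqrt{D\Gamma}$, nor any lower bound on $v_B$.

\section{Preliminaries on the free evolution}\label{s:prelim}

Conjugation by an exponential weight gives $v_0=v_0(d)\ge1$ such that, for every real potential,
\begin{equation}\label{ball}
|u_t(x,y)|\le e^{v_0|t|-2|x-y|}.
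\end{equation}
We also use localization at the spectral edges; see \cite{ASFH} and \cite[Sections 5--7]{St}. Under (A1) there is a compact interval $I_0\subset(-2d-W,2d+W)$ such that
\begin{equation}\label{edge}
\E\sup_t|\langle\delta_x,u_t\one_{\R\setminus I_0}(h)\delta_y\rangle|\le Ce^{-c|x-y|}.
\end{equation}
We fix a compact interval $I\subset(-2d-W,2d+W)$ that contains $I_0$ in its interior.

Let $\tilde\om$ be an independent copy of $\om$. Consider the essentially bounded random operators on $\ell^2(\Z^d)$, depending on $(\om,\tilde\om)$, that are covariant under $\{0\}\times\Z^{d-1}$. They form a von Neumann algebra with the semifinite trace per unit area
\[
\tr A=\sum_{j\in\Z}\E\langle\delta_{je_1},A\delta_{je_1}\rangle .
\]
Let $\|\cdot\|_1,\|\cdot\|_2$ be the associated norms. They are invariant under adjoints and transposition. For $a,b\ge0$ of finite $2$-norm, the Powers--St\o rmer and Connes inequalities \cite[Section 1.2]{Co} state that
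\begin{equation}\label{connes}
\|a-b\|_2^2\le\|a^2-b^2\|_1,\qquad\int_0^\infty\|\one_{a^2>\mu}-\one_{b^2>\mu}\|_2^2\,d\mu\le\|a-b\|_2\|a+b\|_2 .
\end{equation}

If $S$ is a union of layers $\{x_1=j\}$, let $u^S_t$ be the evolution with $\om$ replaced by $\tilde\om$ on $S$. For $t,r\ge0$ define
\begin{align*}
f(t,r)&=\sup_{a\in\R}\|\one_{x_1>a+r}\,u_t\one_{x_1\le a}\|_2,\\
g(t,r)&=\sup_{a\in\R}\ \sup_{S\subset\{x_1>a+r\}}\|(u_t-u_t^S)\one_{x_1\le a}\|_2 .
\end{align*}
By reflection, complex conjugation and taking adjoints, these also bound the corresponding quantities for motion to the left, for negative times, and with the factors in reverse order. From \eqref{ball}, Duhamel's formula and $\|[h,\one_{x_1\le a}]\|_2=\sqrt2$ we get
\begin{equation}\label{basic}
f(t,r)\le\min\{2t,\,Ce^{v_0t-r}\},\qquad g(t,r)\le2W\int_0^tf(s,r)\,ds .
\end{equation}
Writing $u_{2t}-u^S_{2t}=u_t(u_t-u^S_t)+(u_t-u^S_t)u^S_t$ and inserting a cutoff at $a+r'$ in the last term gives
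\begin{equation}\label{grec}
g(2t,r+r')\le2g(t,r)+2f(t,r').
\end{equation}

\section{Proof of Theorem \ref{onebody}}\label{s:one}

Let $\eps\in(0,\frac1{200})$ be the constant to be fixed in Lemma \ref{slab}. Given a time $T$ and a length $L$, put $v=L/T$. We call $(T,L,\zeta)$ \emph{admissible} if $\zeta\ge e^{-\sqrt L}$ and
\begin{equation}\label{adm}
f(T,L)\le\zeta,\qquad f(s,vs+\eps L)\le\zeta,\quad g(s,vs+\eps L)\le\zeta\quad(0\le s\le T).
\end{equation}
Thus $v$ is a speed limit up to an error $\zeta$. We define windows and slabs by
\[
\chi_j=\one_{(j-\eps)L<x_1\le jL},\qquad S_j=\{x:|x_1-(j+\tfrac12)L|\le10\eps L\}.
\]
Everything below also holds, uniformly in $a\in\R$, with $x_1$ replaced by $x_1-a$.

\subsection{Crossing slabs at the maximal speed}

\begin{lemma}\label{slab}
There are $\eps$, $L_0$ and $C$ with the following property. Let $(T,L,\zeta)$ be admissible with $T,L\ge L_0$. If the covariant operators $0\le A\le\chi_0$ and $0\le B\le\chi_1$ depend only on $(\om_x)_{x\notin S_0}$, then
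\[
\|A\|_2+\|B\|_2\le C\big(\|u_TA-Bu_T\|_2+\zeta\big).
\]
\end{lemma}

We prove this in Section \ref{s:slab}. Its consequence is that every slab costs a fixed factor.

\begin{lemma}\label{chain}
There are $c\in(0,1)$ and $C$ such that, for all admissible $(T,L,\zeta)$ with $T,L\ge L_0$ and all integers $m\ge1$,
\[
f\big(4mT,(4m-\eps)L\big)\le(1-c)^mf\big(mT,(m-\eps)L\big)+Cm\zeta .
\]
\end{lemma}
\begin{proof}
Let $p_j=\one_{x_1\le jL}$ and $q_j=\one_{x_1>(j-\eps)L}$, so that $\chi_j=p_jq_j$. Put $Y_j=\chi_{j+1}u_T\chi_j$, and let $K_j$ be the average of $Y_j$ over the potential in all slabs $S_i$ with $i\ne j$. Then $K_j=\chi_{j+1}K_j\chi_j$ is a contraction. Applying the bound on $g$ once to the slabs on the right and once to those on the left gives $\|K_j-Y_j\|_2\le2\zeta$.

By \eqref{adm}, both $(1-p_{j+1})u_Tp_j$ and $q_{j+1}u_T(1-q_j)$ have $2$-norm at most $\zeta$. In $q_{i+n}u_T^np_i$ we insert first the $p_j$, from right to left, and then the $q_j$, from left to right. This gives
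\begin{equation}\label{product}
\|q_{i+n}u_{nT}\,p_i-K_{i+n-1}\cdots K_i\|_2\le4n\zeta .
\end{equation}
Let $\E'$ be the average over the potential in all the slabs, and set
\[
A_j=\E'(K_{j-1}\cdots K_0)(K_{j-1}\cdots K_0)^*,\qquad B_j=\E'(K_{4m-1}\cdots K_j)^*(K_{4m-1}\cdots K_j).
\]
These operators lie between $0$ and $\chi_j$. The $K_j$ are independent under $\E'$, so
\[
A_{j+1}=\E'K_jA_jK_j^*,\qquad B_j=\E'K_j^*B_{j+1}K_j,\qquad\|K_{4m-1}\cdots K_0\|_2^2=\tr(B_{2m}A_{2m}).
\]
In particular, $\|A_{j+1}\|_2\le\|A_j\|_2$ and $\|A_{j+1}\|_2^2=\tr(A_{j+1}K_jA_jK_j^*)$. Since $\tr(A_{j+1}u_TA_ju_T^*)=\tr(A_{j+1}Y_jA_jY_j^*)$, expanding the square yields
\[
\|u_TA_j-A_{j+1}u_T\|_2^2\le\|A_j\|_2^2-\|A_{j+1}\|_2^2+8\zeta\|A_j\|_2 .
\]
Together with Lemma \ref{slab}, this implies $\|A_{j+1}\|_2\le(1-c)\|A_j\|_2+C\zeta$. In the same way, $\|B_j\|_2\le(1-c)\|B_{j+1}\|_2+C\zeta$.

By \eqref{product}, both $\|A_m\|_2$ and $\|B_{3m}\|_2$ are at most $f(mT,(m-\eps)L)+4m\zeta$. We iterate $m$ times from each side, bound $\tr(B_{2m}A_{2m})$ by Cauchy--Schwarz, and use \eqref{product} with $n=4m$.
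\end{proof}

\subsection{Completing the proof of Theorem \ref{onebody}}
We show that there are $p\ge2k+4$ and $K\ge1$ such that
\begin{equation}\label{ind}
f(t,r)\le K\max\{1,t\}^{p-k}r^{-p}\qquad(t\ge0,\ r>0).
\end{equation}
The theorem then follows with $\delta=k/(2p)$, since its left-hand side is at most $2d\,f(t,t^{1-\delta})^2$.

We choose a large integer $m$ depending on $k$ and put $p=m^{3/2}$. Next we choose a large $t_0$ depending on $k$ and $m$. Finally, by \eqref{basic}, we choose $K\ge1$ so that \eqref{ind} holds for $t\le t_0$. By induction over dyadic time intervals, it suffices to prove \eqref{ind} for $t>t_0$, assuming it for all times up to $t/2$.

Write $r=wt$. The desired bound is $\Theta=Kt^{-k}w^{-p}$, and it follows from \eqref{basic} if $w\le t^{-1/2}$ or $w\ge2v_0$. In the remaining case set
\[
T=\frac t{4m},\qquad L=\frac r{4m-\eps},\qquad v=\frac LT,\qquad\zeta_0=KT^{-k}v^{-p}.
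\]
Since $w=(1-\frac\eps{4m})v$, we have
\begin{equation}\label{zeta0}
T^{-k}(4v_0)^{-p}\le\zeta_0\le(4m)^ke^{-\eps\sqrt m/4}\,\Theta .
\end{equation}

We claim that $(T,L,C_k\zeta_0)$ is admissible, with $C_k$ independent of $m$ and $K$. For large $t_0$ we have $T,L\ge L_0$ and $\zeta_0\ge e^{-\sqrt L}$. The induction hypothesis gives $f(T,L)\le\zeta_0$ and, for $s\le T$ and $\sigma\ge1$,
\begin{equation}\label{slack}
f\big(s,v(s+\sigma)\big)\le\zeta_0\Big(\frac T\sigma\Big)^k\min\Big\{1,\frac{\max\{1,s\}}\sigma\Big\}^{k+2}.
\end{equation}
The choice $\sigma=\eps T$ gives the second bound in \eqref{adm}. For the third, put $s_j=2^{-j}s$ and $\sigma_j=(3/4)^j\eps T$, and define $n$ by $1\le2^{-n}T<2$. Then $\sigma_n\ge\eps T^{0.58}\ge4$. Iterating \eqref{grec}, and then using \eqref{basic} and \eqref{slack}, we find
\begin{align*}
g(s,vs+\eps L)&\le2^ng(s_n,v\sigma_n)+\sum_{j<n}2^{j+1}f\big(s_{j+1},v(s_{j+1}+\sigma_j/4)\big)\\
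&\le CTe^{-v\sigma_n}+C_k\zeta_0\sum_{j\ge0}(8/9)^{(k+1)j}.
\end{align*}
As $v\ge t^{-1/2}$, the first term is below $\zeta_0$ for large $t_0$. This proves the claim.

The induction hypothesis at time $mT=t/4$ gives
\[
f\big(mT,(m-\eps)L\big)\le4^k(1-\eps/m)^{-p}\,\Theta\le4^ke^{\sqrt m}\,\Theta .
\]
Lemma \ref{chain} and \eqref{zeta0} now yield
\[
f(t,r)\le\Big((1-c)^m4^ke^{\sqrt m}+C_km^{k+1}e^{-\eps\sqrt m/4}\Big)\Theta .
\]
The bracket is at most $1$ for large $m$, which closes the induction.\qed

\subsection{The scattering form}
We write $S=S_0$, and call an operator \emph{exterior} if it does not depend on $(\om_x)_{x\in S}$. For example, $u_t^S$ is exterior. Let $\om^x$ be obtained from $\om$ by replacing $\om_x$ with a further independent copy $\om_x'$. For covariant $F$ define
\[
\Delta_xF=\frac{F(\om)-F(\om^x)}{\om'_x-\om_x},\qquad\cE(F)=\sum_{x\in S}\sum_{j\in\Z}\E\|\Delta_xF\,\delta_{je_1}\|^2 .
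\]
Then $\sqrt\cE$ is a seminorm. The first lemma shows that a small amplitude has small $\cE$, relative to the time spent in $S$.

\begin{lemma}\label{degree}
Let $F=\sum_iB_iu_{t_i}A_i$ be a finite sum, with $t_i\ge0$, $A_i$ and $B_i$ exterior, $\|A_i\|_2<\infty$ and $\|B_i\|\le1$. Then
\[
\cE(F)\le2\pi\rho_+\|F\|_2\sum_i\int_0^{t_i}\|\one_Su_sA_i\|_2\,ds .
\]
\end{lemma}
\begin{proof}
For $\kappa>0$ and a finite set $Z\subset S$, define a bounded operator $\mathcal N=\sum_{x\in Z}\mathcal N_x$ on $L^2(\PP;\ell^2)$ by
\[
(\mathcal N_x\phi)(\om)=\int\frac{\phi(\om)-\phi(\om^x)}{(\om_x-\om_x')^2+\kappa^2}\,\rho(\om_x')\,d\om_x' .
\]
The commutator $[\mathcal N_x,\om_x]$ maps $\phi$ to the convolution of $\rho\phi$ with $s/(s^2+\kappa^2)$ in the variable $\om_x$. The Fourier transform of this kernel is bounded by $\pi$, so the commutator has norm at most $\pi\rho_+$. Moreover,
\[
[\mathcal N,h]=\sum_{x\in Z}|\delta_x\rangle\langle\delta_x|\otimes[\mathcal N_x,\om_x].
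\]
Since $\mathcal N$ annihilates $A_i\delta_y$ and commutes with $B_i$, Duhamel's formula gives
\[
\|\mathcal NF\delta_y\|\le\pi\rho_+\sum_i\int_0^{t_i}\|\one_Su_sA_i\delta_y\|\,ds,
\]
with norms in $L^2(\PP;\ell^2)$. As $\kappa\downarrow0$ and $Z\uparrow S$, the sum $2\sum_j\langle F\delta_{je_1},\mathcal NF\delta_{je_1}\rangle$ increases to $\cE(F)$. The claim follows by Cauchy--Schwarz.
\end{proof}

The second lemma bounds forward scattering by backward scattering.

\begin{lemma}\label{recip}
For exterior orthogonal projections $P,Q$ and $G=G(z)$ with $\im z>0$,
\[
2\cE(QGP)\le\cE(\bar PGP)+\cE(QG\bar Q).
\]
\end{lemma}
\begin{proof}
By covariance, $\cE(F)=\sum_{x\in S\cap\Z e_1}\E\|\Delta_xF\|_{\rm HS}^2$. Since $G$ equals its transpose, the rank-one resolvent formula gives $\Delta_xG=\gamma\,\phi\phi^{\mathsf T}$, with $\phi=G\delta_x$ and a scalar $\gamma$. The three squared Hilbert--Schmidt norms are therefore $|\gamma|^2$ times $\|Q\phi\|^2\|\bar P\phi\|^2$, $\|\bar P\phi\|^4$ and $\|Q\phi\|^4$, respectively.
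\end{proof}

Finally, scattering occurs at a positive rate. Let $\E_Z$ denote integration over $(\om_y)_{y\in Z}$ with all other variables fixed in $J$. Write $\E_y=\E_{\{y\}}$ and
\[
r_y=\E_y\im G(z)(y,y).
\]

\begin{proposition}\label{rate}
There are $R$ and $C$ with the following property. Let $z=E+i\eta$ with $E\in I$ and $0<\eta\le1$. Let $Z=\Lambda_R(x)$, let $\psi\in\ell^2$ be a fixed vector vanishing on $Z$, and put $\Phi=G(z)\psi$. Then
\[
\E_Z|\Phi(x)|^2\le\sum_{y\in Z}\E_Z\Big[\Big(Cr_y+\frac1{100|Z|}\Big)|\Phi(y)|^2\Big].
\]
\end{proposition}

This is proved in Section \ref{s:rate}. To apply it, let $S'=\{|x_1-L/2|\le5\eps L\}$, assume $5\eps L\ge R$, and let $P$ be exterior with $\one_SP=0$. We take $\psi=P\delta_{je_1}$ and sum over $j$ and $x\in S'$. Since $\Delta_yG=G(\om^y)|\delta_y\rangle\langle\delta_y|G(\om)$ and $\eta\|G\delta_y\|^2=\im G(y,y)$, we obtain
\begin{equation}\label{golden}
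\|\one_{S'}GP\|_2^2\le C\eta\,\cE(GP)+\tfrac1{100}\|\one_SGP\|_2^2\qquad(E\in I).
\end{equation}

\subsection{Proof of Lemma \ref{slab}}\label{s:slab}
In this proof $C$ and $c$ do not depend on $\eps$. Fix a sufficiently small $\eps$ and suppose that the lemma fails. Then there is a sequence of admissible triples and operators with $T,L\to\infty$ and
\[
\|u_TA-Bu_T\|_2+\zeta=o(\|A\|_2).
\]
All $o(\cdot)$ terms refer to this sequence and are uniform in the time variables.

\medskip
\textbf{Step 1. Reduction to almost stationary projections.}
Let $\hat\chi_j=\one_{|x_1-jL|\le3\eps L}$, and define $a\ge0$ by
\[
a^2=\frac1{\eps T}\int_0^{\eps T}(\hat\chi_0u^S_sA)(\hat\chi_0u^S_sA)^*\,ds .
\]
Define $b$ in the same way from $\hat\chi_1$ and $B$. Both are exterior contractions. By \eqref{adm}, $\|\hat\chi_0u^S_sA-u_sA\|_2\le3\zeta$ for $s\le\eps T$, and similarly for $B$. Hence $\|a\|_2$ and $\|b\|_2$ equal $(1+o(1))\|A\|_2$, and for $0\le s\le\eps^2T$,
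\[
\|u_Ta^2u_T^*-b^2\|_1=o(\|a\|_2^2),\qquad\|u_sa^2u_s^*-a^2\|_1\le(2\eps+o(1))\|a\|_2^2 .
\]
Let $P_\mu=\one_{a^2>\mu}$ and $Q_\mu=\one_{b^2>\mu}$. By \eqref{connes}, there is $\kappa=o(1)$ such that eventually
\[
\int_0^1\bigg(\frac{\|u_TP_\mu-Q_\mu u_T\|_2^2+\zeta^2}\kappa+\frac1{3\sqrt\eps}\int_0^{\eps^2T}\|[u_s,P_\mu]\|_2^2\,\frac{ds}{\eps^2T}\bigg)d\mu\le2\|a\|_2^2 .
\]
The right side equals $2\int_0^1\|P_\mu\|_2^2\,d\mu$, so we can choose $\mu$ at which the integrand is at most $2\|P_\mu\|_2^2$. This gives exterior projections $P\le\hat\chi_0$ and $Q\le\hat\chi_1$ such that $N=\|P\|_2>0$ and
\begin{equation}\label{PQ}
\|u_TP-Qu_T\|_2+\zeta=o(N),\qquad\int_0^{\eps^2T}\|[u_s,P]\|_2^2\,\frac{ds}{\eps^2T}\le6\sqrt\eps\,N^2 .
\end{equation}

\medskip
\textbf{Step 2. Position of the wave.}
Up to $o(N)$ in $2$-norm, $u_tP$ equals $u_{t-T}Qu_T$. Thus \eqref{adm} gives
\begin{equation}\label{pos}
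\begin{aligned}
\|\one_{x_1>vt+4\eps L}\,u_tP\|_2&=o(N)&&(0\le t\le T),\\
\|\one_{x_1<L-v|t-T|-4\eps L}\,u_tP\|_2&=o(N)&&(0\le t\le2T).
\end{aligned}
\end{equation}
Put $t_\pm=(\frac12\pm15\eps)T$ and $t_*=1.4\,T$. Then $\|\one_Su_tP\|_2=o(N)$ on $[0,t_*]\setminus[t_-,t_+]$, and therefore
\begin{equation}\label{dwell}
\int_0^t\|\one_Su_sP\|_2\,ds\le\begin{cases}o(TN),&t\le t_-,\\31\eps TN,&t\le t_*,\\tN,&\text{always.}\end{cases}
\end{equation}
Let $\mathfrak e(t)=\cE(u_tP)/(TN^2)$. By Lemma \ref{degree}, $\mathfrak e(t)$ is bounded by $o(1)$, $C\eps$ and $Ct/T$ in these three ranges.

For $t_+\le t\le t_*$, the distance from $S$ to the support of $\hat\chi_1$ exceeds $v|t-T|+\eps L$. Hence $F=u_tP-u^S_{t-T}u_TP$ has $2$-norm $o(N)$, and Lemma \ref{degree} gives $\cE(F)=o(TN^2)$. Since $u^S_{t-T}$ is an exterior unitary,
\begin{equation}\label{const}
\mathfrak e(t)=\mathfrak e(T)+o(1)\qquad(t_+\le t\le t_*).
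\end{equation}

\medskip
\textbf{Step 3. The wave is scattered.}
Set $\lambda=\eps^{-1/2}$ and $\eta=\lambda/T$. Since $G(E+i\eta)=i\int_0^\infty e^{iEt-\eta t}u_t\,dt$, Plancherel's theorem converts energy integrals of $\|\cdot\|_2^2$ and $\cE$ into time integrals with weight $2\pi e^{-2\eta t}$.

Energies outside $I$ are negligible on the left of \eqref{golden}. Indeed,
\[
\int_{\R\setminus I}\|G\one_{I_0}(h)P\|_2^2\,dE\le CN^2,\qquad\int_\R\|\one_{S'}G\one_{\R\setminus I_0}(h)\hat\chi_0\|_2^2\,dE\le CTe^{-cL},
\]
where the second bound uses \eqref{edge}. Both are $o(TN^2)$, because $e^{-\sqrt L}\le\zeta=o(N)$.

By \eqref{pos}, $\|\one_{S'}u_tP\|_2=(1-o(1))N$ for $|t-T/2|\le\eps T$. Integrating \eqref{golden} over $I$ therefore gives
\[
C\eta\int_0^\infty e^{-2\eta t}\mathfrak e(t)\,dt\ge\Big(2\eps e^{-2\sqrt\eps}-\tfrac{30}{100}\eps e^{30\sqrt\eps}-e^{-1.8\lambda}-o(1)\Big)e^{-\lambda}\ge\eps e^{-\lambda}.
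\]
By Step 2, the left side is at most $Ce^{-\lambda}\big(\eps^{3/2}+\mathfrak e(T)+e^{-1.8\lambda}+o(1)\big)$. For small $\eps$ we conclude that
\begin{equation}\label{scat}
\mathfrak e(T)\ge c\eps .
\end{equation}

\medskip
\textbf{Step 4. The scattering is forward.}
Let $t=T+s$ with $0\le s\le\eps^2T$. We have $\|(1-Q)u_tP\|_2\le\|[u_s,P]\|_2+o(N)$. By \eqref{PQ}, \eqref{dwell} and Lemma \ref{degree}, the average of $\cE((1-Q)u_tP)$ over these $t$ is at most $C\eps^{5/4}TN^2$. Since $Q$ is exterior,
\[
\cE(u_tP)=\cE(Qu_tP)+\cE((1-Q)u_tP).
\]
Hence \eqref{const} and \eqref{scat} imply
\begin{equation}\label{fwd}
\int_0^\infty e^{-2\eta t}\cE(Qu_tP)\,dt\ge c\eps^3e^{-2\lambda}T^2N^2 .
\end{equation}
On the other hand, $\bar P\le\hat\chi_0$, so \eqref{pos} gives $\|\bar Pu_tP\|_2=o(N)$ on $[t_-,t_*]$. By Lemma \ref{degree} and \eqref{dwell}, $\cE(\bar Pu_tP)$ is $o(TN^2)$ on all of $[0,t_*]$, and at most $CtN^2$ afterwards. Thus
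\begin{equation}\label{bwd}
\int_0^\infty e^{-2\eta t}\cE(\bar Pu_tP)\,dt\le\big(Ce^{-2.8\lambda}+o(1)\big)T^2N^2 .
\end{equation}
Transposing \eqref{PQ} gives $\|u_T\bar Q-\bar Pu_T\|_2=o(N)$. So $\bar Q$ satisfies the mirror images of \eqref{pos} and \eqref{dwell}, and \eqref{bwd} also holds for $Qu_t\bar Q$.

Lemma \ref{recip}, integrated over $E\in\R$, now yields $c\eps^3e^{-2\lambda}\le Ce^{-2.8\lambda}$. This is false for small $\eps$, since $\lambda=\eps^{-1/2}$.\qed

\section{Proof of Theorem \ref{main}}\label{s:many}

Fix $\delta$ from Theorem \ref{onebody} with $k=3d+7$. We first construct a metric in which the free evolution is slow at all times.

\begin{lemma}\label{metric}
For all large $T$ and all $x\in\Z^d$ there are a random $1$-Lipschitz function $\varphi\ge0$ with $\varphi(x)=0$, and a random variable $N_x\ge0$ with $\E e^{N_x}\le C$, such that almost surely
\begin{align}
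\varphi(y)&\ge c|x-y|-TN_x,\label{fpp}\\
\sum_{y'}|u_t(y,y')|\,e^{(\varphi(y')-\varphi(y))/T}&\le C(1+t)^de^{\gamma t},\qquad\gamma=2T^{-1-\delta},\label{weighted}
\end{align}
for all $y\in\Z^d$ and $t\ge0$. The constants do not depend on $T$.
\end{lemma}
\begin{proof}
Let $\ell=T^{1-\delta}$ and $D=\lceil v_0T\rceil$. Let $u^{(y)}$ be the evolution with the potential set to zero outside $\Lambda_D(y)$. By \eqref{ball} and Duhamel's formula, $\|(u_T-u^{(y)}_T)\delta_y\|\le Ce^{-D/2}$. Call $y$ \emph{bad} if $|u^{(y)}_T(y',y)|>T^{-d-3}$ for some $y'$ with $|y'-y|>\ell$. By Theorem \ref{onebody} and Markov's inequality, this has probability at most $CT^{-d-1}$.

Join any two sites at maximum-norm distance $1$ by an edge. The edge has length $0$ if both ends lie in $\Lambda_D(y)$ for some bad $y$, and length $1$ otherwise. Let $\varphi$ be the resulting distance from $x$. It is $1$-Lipschitz, and it is constant on $\Lambda_D(y)$ for each bad $y$.

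\smallskip
\emph{Proof of \eqref{fpp}.} Tile $\Z^d$ by cubes of side $D$. Call a cube \emph{spoiled} if some cube within index distance $2$ contains a bad site. This has probability at most $C/T$, and these events are independent for cubes at mutual index distance at least $7$.

There are at most $3^{dn}$ self-avoiding chains of $n$ touching cubes that start from the cube of $x$. The probability that one of them has at least $n/2$ spoiled cubes is at most
\[
(2\cdot3^d)^n(C/T)^{n/(2\cdot13^d)}\le e^{-2n}
\]
for large $T$. Let $N_x$ be the maximum of $3^d$ and all $n$ for which this happens. Then $\E e^{N_x}\le C$.

If $|x-y|>DN_x$, every path from $x$ to $y$ visits a chain of $n\ge|x-y|/D>N_x$ cubes. For each unspoiled cube of the chain, the path uses at least $D$ edges of length $1$ in the surrounding block of $3^d$ cubes. Each edge lies in at most $3^d$ blocks, so the path has length at least $|x-y|/(2\cdot3^d)$. This proves \eqref{fpp}, once $c$ is so small that $cD\le T$.

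\smallskip
\emph{Proof of \eqref{weighted}.} Write $u_T=u'+u''$, where $u'$ retains the entries with $|\varphi(y')-\varphi(y)|\le\ell$. If $u''(y',y)\ne0$ and $|y'-y|\le D$, then $|y'-y|>\ell$ and $y$ is not bad, so $|u''(y',y)|\le2T^{-d-3}$. The remaining entries are bounded by $e^{-|y'-y|}$. By Schur's test, $u''$ and $e^{-\varphi/T}u''e^{\varphi/T}$ have norm at most $CT^{-3}$.

The entire function $s\mapsto e^{-s\varphi}u'e^{s\varphi}$ has norm at most $C_Te^{\ell|\operatorname{Re}s|}$, and its norm equals $\|u'\|$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle, its norm is at most $\|u'\|e^{\ell|\operatorname{Re}s|}$. Therefore
\[
\|e^{-\varphi/T}u_Te^{\varphi/T}\|\le e^{\ell/T}(1+CT^{-3})+CT^{-3}\le e^{\gamma T}.
\]
Since $\|e^{-\varphi/T}he^{\varphi/T}-h\|\le C/T$, it follows that $\|e^{-\varphi/T}u_te^{\varphi/T}\|\le Ce^{\gamma t}$ for all $t\ge0$. We use this for the terms of \eqref{weighted} with $|y-y'|\le v_0t$, and \eqref{ball} for the others.
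\end{proof}

We now take $T=U^{-1/(2d+2)}$, fix $x$, and normalize $\|B\|=1$. Let
\[
b_y(t)=\max_\sigma\max\big\{\|[\tau_t(a_{y\sigma}),B]\|,\ \|[\tau_t(a^*_{y\sigma}),B]\|\big\}.
\]
Then $b_y(t)\le2$, and $b_y(0)=0$ for $y\notin Y$. In the interaction picture,
\[
\tau_t(a_{y\sigma})=\sum_{y'}u_t(y,y')a_{y'\sigma}+i\int_0^t\sum_{y'}u_{t-s}(y,y')\,\tau_s\big([V(s),a_{y'\sigma}]\big)\,ds .
\]
By (A2), $[V(s),a_{y'\sigma}]$ is a sum of a bounded number of odd monomials supported in $\Lambda_{2R_*}(y')$, with coefficients at most $CU$. The graded Leibniz rule gives
\[
\big\|\big[\tau_s([V(s),a_{y'\sigma}]),B\big]\big\|\le CU\max_{|y''-y'|\le2R_*}b_{y''}(s).
\]
The same bounds apply to the adjoints. By \eqref{weighted}, the bounded function $M(t)=\sup_ye^{-\varphi(y)/T}b_y(t)$ therefore satisfies
\[
M(t)\le C(1+t)^de^{\gamma t}M(0)+CU\int_0^t(1+t-s)^de^{\gamma(t-s)}M(s)\,ds .
\]
Because $\gamma\ge T^{-3/2}$, we have $CU\int_0^\infty(1+s)^de^{-\gamma s}ds\le CU^{1/4}\le\frac12$ for small $U$. Hence $\sup_te^{-2\gamma t}M(t)\le C\gamma^{-d}M(0)$, and \eqref{fpp} gives
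\begin{equation}\label{single}
b_x(t)\le CU^{-3/4}e^{N_x}\exp\Big(-\frac cT\Big(\dist(x,Y)-\frac4cT^{-\delta}t\Big)\Big).
\end{equation}

To treat a general $A$, let $m_1,\dots,m_{2\nu|X|}$ be the Majorana operators in $X$, with $m_i^2=1$, and let $B'=\tau_t^{-1}(B)$. Consider the maps $O\mapsto\frac12(O\pm m_iOm_i)$, with the sign given by the parity of $B$. They are commuting contractions, and the $i$th one changes $B'$ by at most $\frac12\|[m_i,B']\|$. Their product maps $B'$ to an operator whose graded commutator with every $m_i$, and hence with $A$, vanishes. Thus
\[
\|[\tau_t(A),B]\|\le4\nu\|A\|\sum_{x\in X}b_x(t).
\]
Set $\alpha=\delta/(2d+3)$ and $\Xi_x=CU^{-3/4}e^{N_x}$ with $C$ large. For small $U$ we have $c/T\ge\sqrt U$, $4T^{-\delta}/c\le U^\alpha$, $\Xi_x\ge2$ and $\E\,\Xi_x\le U^{-1}$. If $\dist(X,Y)\ge U^\alpha t$, then \eqref{LRB} follows from \eqref{single}. Otherwise it is trivial.\qed

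\section{Proof of Proposition \ref{rate}}\label{s:rate}

We abbreviate $G_{xy}=G(z)(x,y)$ and $\Phi_x=\Phi(x)$. All estimates are uniform in $z$, $\psi$ and the variables that are not integrated. For $x\ne y$, the Schur complement formula gives
\begin{equation}\label{schur}
\begin{gathered}
G_{yy}=\frac1{\om_y-\Sigma},\qquad G_{xy}=\beta G_{yy},\qquad G_{xx}=a+\beta^2G_{yy},\\
\Phi_y=\phi\,G_{yy},\qquad\Phi_x=b+\beta\Phi_y,
\end{gathered}
\end{equation}
where $\Sigma,\beta,a,b,\phi$ do not depend on $\om_y$ and $\im\Sigma>0$. In particular $r_y\le\pi\rho_+$.

We also use the following fact. For a finite set $Z$ and a compact set $\mathcal K\subset\mathbb C^Z$,
\begin{equation}\label{poly}
\lim_{\theta\downarrow0}\ \sup_q\ \PP\Big(|q(\om)|<\theta\max_{\mathcal K}|q|\Big)=0,
\end{equation}
where $q$ ranges over the polynomials in $(\om_y)_{y\in Z}$ that are affine in each variable. This follows from compactness of the unit sphere of coefficients, since a nonzero polynomial vanishes with probability zero.

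We begin with a local version of Wegner's lower bound on the density of states \cite{We}.

\begin{lemma}\label{wegner}
There are $R_1$ and $c>0$ such that $\E_{\Lambda_{R_1}(x)}\,r_x\ge c$.
\end{lemma}
\begin{proof}
\emph{Step 1. The bound holds at some nearby site.}
Choose $\theta\in(0,W/2)$ with $I+[-3\theta,3\theta]\subset(-2d-W,2d+W)$. Let $Z_0=\Lambda_{R_0}(x)$. Let $\om^\pm$ be potentials that agree with $\om$ off $Z_0$ and satisfy $\pm\om_y^\pm\in[W-\theta,W]$ on $Z_0$. In a large finite box, let $\xi(E')\ge0$ be the number of eigenvalues below $E'$ for $\om^-$ minus that for $\om^+$.

Let $n_0$ be the integrated density of states at zero potential. Decoupling $Z_0$ is a perturbation of rank $O(R_0^{d-1})$. For $|E'-E|\le\theta$, the min-max principle therefore gives
\[
\xi(E')\ge\big(n_0(E'+W-\theta)-n_0(E'-W+\theta)-o(1)\big)|Z_0|\qquad(R_0\to\infty),
\]
uniformly. As $n_0$ is continuous and strictly increasing on $[-2d,2d]$, we can fix $R_0$ so that $\xi(E')\ge1$ for these $E'$.

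Now raise the potential from $\om^-$ to $\om^+$ one site at a time. Since $\partial_{\om_y}\log\det(h-z)=G_{yy}$,
\[
\sum_{y\in Z_0}\int_{\om^-_y}^{\om^+_y}\im G_{yy}\,d\om_y=\int\xi(E')\im\frac1{E'-z}\,dE'\ge2\arctan\theta .
\]
Letting the box increase to $\Z^d$ and averaging over $\om^\pm$ gives $\sum_{y\in Z_0}\E_{Z_0}r_y\ge c$. Put $R_1=dR_0+2$ and $Z_1=\Lambda_{R_1}(x)$. Since $r_y\le\pi\rho_+$, there is $y\in Z_0$ such that $r_y\ge c_1$ with probability at least $c_1$ under $\E_{Z_1}$. If $y=x$ we are done.

\smallskip
\emph{Step 2. Transfer from $y$ to $x$.}
Write $(\om_y-\bar\Sigma)/(\om_y-\Sigma)=e^{i\vartheta}$. Then $G_{yy}=i(1-e^{i\vartheta})/(2\im\Sigma)$ and $|d\vartheta/d\om_y|=2\im G_{yy}\le2/\im\Sigma$. Thus $J$ corresponds to an arc of length at least $2r_y/\rho_+$. Since $\im G_{xx}>0$ for all real $\om_y$, \eqref{schur} implies
\[
\im G_{xx}\ge\frac{|\beta|^2}{2\im\Sigma}\big(1+\cos(\vartheta-\vartheta_0)\big)
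\]
for some $\vartheta_0$. Integrating over the arc gives $\E_y\im G_{xx}\ge c|\beta|^2r_y^3$. It remains to find $c_2>0$ such that $|\beta|\ge c_2$ with probability at least $1-c_1/2$.

\smallskip
\emph{Step 3. The ratio $\beta=G_{xy}/G_{yy}$ is rarely small.}
Let $\hat G$ be the resolvent with the potential on $Z_1$ replaced by $-iN$, where $N>0$. By dissipativity, its entries in $Z_1\times Z_1$ are bounded by $1/N$. Let $n$ be the graph distance from $x$ to $y$. Iterating the equation for $\hat G_{\cdot\,y}$ $n+1$ times gives
\[
\hat G_{xy}=m_{xy}(-iN-z)^{-n-1}+O(N^{-n-2}),
\]
where $m_{xy}\ge1$ counts shortest paths. We fix $N$ so large that $|\hat G_{xy}|\ge c$.

On $Z_1$ we have the matrix identity $G=(1+\hat G(\om+iN))^{-1}\hat G$. By Cramer's rule, $\beta=q_1(\om)/q_2(\om)$, where $q_1,q_2$ are affine in each variable and have bounded coefficients, and $q_1=\hat G_{xy}$ at $\om\equiv-iN$. The claim follows from \eqref{poly}.
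\end{proof}

We must still exclude that the weight $|\Phi_x|^2$ concentrates where the $r_y$ are small. For $y\ne y'$ and $0<\kappa\le\frac12$, define the event
\[
\mathcal A_{yy'}=\big\{|G_{y'y'}|\max\{1,|G_{yy}|\}\le\kappa|G_{yy'}|^2\big\}.
\]

\begin{lemma}\label{rare}
For every $x$ we have $\E_y[\one_{\mathcal A_{yy'}}|\Phi_x|^2]\le C\kappa\,\E_y|\Phi_x|^2$.
\end{lemma}
\begin{proof}
Assume that the event occurs for some $\om_y\in J$, and put $w=\om_y-\Sigma$. By \eqref{schur} for the pair $y',y$, the event reads $|1-w/w_0|\max\{1,|w|\}\le\kappa$, where $w_0=-\beta^2/a$ is finite and nonzero. Put $s=\min\{1,|w_0|\}$. On the event we have $|w-w_0|\le|w_0|/2$ and $|w-w_0|\le2\kappa s$, so it lies in an interval of length $4\kappa s$.

Choose an interval $J'\subset J$ of length $s\min\{2W,\frac14\}$ that meets the event. On $J'$ and on the event, $|w|$ is comparable to $|w_0|$. Moreover, $w\Phi_x$ is affine in $\om_y$. Hence the supremum of $|\Phi_x|^2$ on the event is at most $C$ times its average over $J'$, which proves the lemma.
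\end{proof}

\begin{lemma}\label{nonres}
Let $Z_1=\Lambda_{R_1}(x)$. For all $M\ge1$ and $\theta>0$ there is $C_{M,\theta}$ such that
\[
\E_{Z_1}\big[\one_{|G_{xx}|\le M}|\Phi_x|^2\big]\le C_{M,\theta}\,\E_{Z_1}\big[r_x|\Phi_x|^2\big]+\theta\sum_{y\in Z_1}\E_{Z_1}|\Phi_y|^2 .
\]
\end{lemma}
\begin{proof}
For $y\ne x$ and $N\ge1$ let $\mathcal B_y=\{|G_{yy}|\ge N,\ |\beta|^2\le M/(\kappa N)\}$, with $\beta=G_{xy}/G_{yy}$. This event has probability at most $C/N$ in the variable $\om_y$. Using $\Phi_x=b+\beta\Phi_y$ and $|b|^2\le2\E_y(|\Phi_x|^2+|\beta\Phi_y|^2)$, we get
\[
\E_y\big[\one_{\mathcal B_y}|\Phi_x|^2\big]\le\frac{CM}{\kappa N}\,\E_y\big(|\Phi_x|^2+|\Phi_y|^2\big).
\]
Choose $\kappa$ small and then $N$ large. By this bound and Lemma \ref{rare}, the events $\mathcal A_{yy'}$ and $\mathcal B_y$ with $y,y'\in Z_1$ together contribute at most the last term of the claim.

Suppose that none of them occurs at $\om$, and that $|G_{xx}|\le M$. If $|G_{yy}|\ge N$ for some $y\ne x$ in $Z_1$, the failure of $\mathcal A_{yx}$ would imply $\mathcal B_y$. So all diagonal entries of $G$ on $Z_1$ are bounded in terms of $M$ and $\theta$. The failure of the $\mathcal A_{yy'}$ then bounds the other entries.

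Let $\om^\circ$ be an independent resampling of $\om$ on $Z_1$. On $Z_1$ we have
\begin{equation}\label{move}
\Phi=\big(1+G(\om^\circ-\om)\big)\Phi^\circ,\qquad\Phi^\circ=\Phi(\om^\circ).
\end{equation}
By Cramer's rule, $|\Phi^\circ_x|\ge c_{M,\theta}|q(\om^\circ)|$, where $q$ is affine in each variable and $q(\om)=\Phi_x$. By Lemma \ref{wegner}, $r_x(\om^\circ)\ge c$ with probability at least $c$. Hence \eqref{poly} gives the pointwise bound $|\Phi_x(\om)|^2\le C_{M,\theta}\E_{Z_1}[r_x|\Phi_x|^2]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}]
Let $R=R_1+2$. The equation $(h-z)\Phi=0$ holds at $x\pm e_1$. Therefore each of the sets $\{y\in\Lambda_2(x):\pm(y_1-x_1)>0\}$ contains a site with $|\Phi_y|\ge c|\Phi_x|$. It follows that
\[
|\Phi_x|^2\le C\sum_Ym_Y,\qquad m_Y=\min_{y\in Y}|\Phi_y|^2,
\]
where $Y$ ranges over the three-element subsets of $\Lambda_2(x)$. Fix $Y$, let $d_y=W-|\om_y|$, and take $N\ge\max\{1,W\}$. We distinguish four cases.

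\smallskip
\emph{Case 1: $|G_{yy}|\ge2/d_y$ for some $y\in Y$.} Then $|\om_y-\Sigma|\le d_y/2$, which implies $r_y\ge\pi\rho_-/2$. Hence $m_Y\le Cr_y|\Phi_y|^2$.

\smallskip
\emph{Case 2: $|G_{yy}|\le2N/W$ for some $y\in Y$.} We apply Lemma \ref{nonres} at $y$, with $M=2N/W$.

\smallskip
\emph{Case 3: $\mathcal A_{yy'}$ occurs for some $y\ne y'$ in $Y$.} By Lemma \ref{rare}, the contribution to $\E_Zm_Y$ is at most $C\kappa\sum_{y\in Y}\E_Z|\Phi_y|^2$.

\smallskip
\emph{Case 4: none of the above.} Then $d_y<W/N$ and $|G_{yy'}|^2\le4/(\kappa d_yd_{y'})$ for all $y,y'\in Y$. Define $\om^\circ$ by moving each $\om_y$, $y\in Y$, towards $0$ until its distance from $\partial J$ is $Nd_y$. We evaluate the resolvent identity \eqref{move} at the site of $Y$ with the largest $d_y$, and obtain
\[
m_Y\le C\kappa^{-1}N^2\sum_{y\in Y}|\Phi_y^\circ|^2 .
\]
The map $\om\mapsto\om^\circ$ is injective and has Jacobian $N^3$. So this case contributes at most $C(\kappa N)^{-1}\sum_{y\in Y}\E_Z|\Phi_y|^2$.

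\smallskip
We choose $\kappa$ small, then $N$ large, and finally $\theta$ in Lemma \ref{nonres} small. The total coefficient of each $\E_Z|\Phi_y|^2$ is then below $1/(100|Z|)$, as required.
\end{proof}

\end{document}
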